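\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gk}{\mathfrak k}
\newcommand{\gG}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathbf D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Global controllability of wave maps in every dimension]
{Global controllability of wave maps into symmetric spaces in every dimension}
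\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which pairs of smooth states can be joined by the internally
controlled wave maps equation on a flat torus of any dimension $d\ge2$, when the
target is a sphere or any other complete locally symmetric space. The
uncontrolled region is assumed to lift to a compact subset of $\R^d$, of diameter
$D$. In any time $T>3D$, two states can be joined if and only if they are
homotopic and their free evolutions stay smooth in the parts of spacetime that
finite speed of propagation shields from the control. The states may be
arbitrarily large. The proof uses thin converging pulses, whose Lie brackets
generate an infinite-dimensional algebra of hidden symmetries.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The wave maps}
Let $\N$ be a complete connected Riemannian manifold, isometrically embedded as a
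closed submanifold of some $\R^L$. Write $B$ for its second fundamental form and
$\Pi(p)$ for the orthogonal projection onto $T_p\N$. Let $\T^d$ be a flat torus.
For an $\N$-valued map $\phi$ on a region of $\R\times\T^d$ or of $\R^{1+d}$, set
\[
 \W(\phi):=D^\alpha\partial_\alpha\phi
 =\Box\phi-B(\phi)(\partial^\alpha\phi,\partial_\alpha\phi),
 \qquad \Box=-\partial_t^2+\Delta .
\]
\emph{Wave maps} are the solutions of $\W(\phi)=0$. For $\N=\Sp^k$ the equation
reads $\Box\phi=(|\phi_t|^2-|\nabla\phi|^2)\phi$. A \emph{state} is a smooth map
$\mathbf a=(a_0,a_1)$ from $\T^d$ to $T\N$, and $\phi[t]=(\phi,\phi_t)(t)$. The
energy $E=\int(|\phi_t|^2+|\nabla\phi|^2)\,dx$ is conserved.

When $d=1$, smooth wave maps never break down. The dimension $d=2$ is energy
critical: solutions are regular below the energy of the least harmonic sphere
\cite{ST}, and may blow up above it \cite{KST,RR}. For $d\ge3$ the equation is
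supercritical, and there are self-similar singularities \cite{Sh}; see \cite{DM}
for their stability.

\subsection{The controlled wave maps}
Fix an open set $\omega\subset\T^d$ with non-empty complement $K$, and consider
\begin{equation}\label{eq:cwm}
 \W(\phi)=\Pi(\phi)f ,
\end{equation}
where the $\R^L$-valued control $f$ acts only in $\omega$.

The study of \eqref{eq:cwm} was begun by Krieger and Xiang \cite{KX}. For $d=1$
and $\N=\Sp^k$ they proved exact controllability between states of energy less
than $2\pi$, and they conjectured that for maps from the circle homotopy is the
only obstruction. Coron, Krieger and Xiang proved this for spheres \cite{CKX1},
and then for all compact orientable targets \cite{CKX2}. The first problem on the
list of further directions in \cite{CKX2} is to treat higher dimensions and, in
particular, the formation of singularities.

The arguments of \cite{KX,CKX1,CKX2} damp the solution until it is close to a
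steady state. The same scheme underlies large-data controllability of defocusing
semilinear waves \cite{DLZ,La}. It needs the damped flow to exist for a long
time, and this is not available for wave maps into spheres when $d\ge2$. On the
parabolic side, Xiang \cite{Xi} has recently used comparison arguments to create
blow-up of the corotational harmonic map heat flow on the disk by a boundary
control, and to prevent it for a class of data. We address two questions.

\smallskip
\noindent\textbf{Question 1:} \emph{Which singularities of wave maps can be
prevented by a localized force?}

\noindent\textbf{Question 2:} \emph{Which pairs of states can be joined when
$d\ge2$?}

\subsection{Two obstructions}
A trajectory of \eqref{eq:cwm} is a homotopy, so the position maps of its end
states are homotopic. A second obstruction appears when $d\ge2$. Put
\[
 \varrho(x):=\dist(x,\omega),\qquad
 \mathcal D:=\{(t,x):\ 0\le t\le\varrho(x)\}.
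\]
No control influences the solution in $\mathcal D$. We call a state $\mathbf a$
\emph{forward regular} if there is a smooth wave map with Cauchy data $\mathbf a$
on a neighborhood of $\mathcal D$ in $[0,\infty)\times\T^d$. We call
$\mathbf b=(b_0,b_1)$ \emph{backward regular} if $(b_0,-b_1)$ is forward regular.

Our geometric hypothesis is the following.
\begin{itemize}
\item[\textbf{(L)}] The covering $\R^d\to\T^d$ maps some compact set
$\widetilde K$ bijectively onto $K$. We put $D:=\diam\widetilde K$.
\end{itemize}
On the circle, every non-empty open $\omega$ has this property. On
$(\R/2\pi\mathbb Z)^d$ it holds whenever $\omega$ contains the hypersurfaces
$\{x_j=0\}$, however thin $\omega$ is. It implies $\varrho\le D$.

\subsection{Main results and the strategy of proofs}
We show that there is no third obstruction when $\N$ is locally symmetric. This
class contains the spheres, the projective spaces, the Grassmannians, the compact
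Lie groups with bi-invariant metrics, their non-compact duals, and all smooth
quotients of these.

\begin{theorem}[Global exact controllability]\label{thm:main}
Let $d\ge2$, let $\N$ be complete, connected and locally symmetric, and assume
{\rm\textbf{(L)}}. Let $T>3D$. For any two states $\mathbf a,\mathbf b$ the
following are equivalent.
\begin{itemize}
\item[(i)] There is $f\in C_c^\infty((0,T)\times\omega;\R^L)$ such that
\eqref{eq:cwm} has a smooth solution on $[0,T]\times\T^d$ with
$\phi[0]=\mathbf a$ and $\phi[T]=\mathbf b$.
\item[(ii)] The maps $a_0,b_0$ are homotopic, $\mathbf a$ is forward regular, and
$\mathbf b$ is backward regular.
\end{itemize}
\end{theorem}

Thus every singularity that lies beyond $\mathcal D$ can be avoided, however
close to $\mathcal D$ it is, and the control time does not depend on the states.
We single out two special cases. The second is the energy-critical counterpart of
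the theorem of \cite{KX}.

\begin{cor}\label{cor}
Assume {\rm\textbf{(L)}} and let $T>3D$.
\begin{itemize}
\item[(a)] In any dimension $d\ge2$, two homotopic smooth harmonic maps into a
complete locally symmetric space can be joined in time $T$.
\item[(b)] If $d=2$ and $\N=\Sp^k$ with $k\ge2$, then any two states of energy
less than $8\pi$ can be joined in time $T$.
\end{itemize}
\end{cor}

The universal cover of $\N$ splits as $\R^{n_0}\times\M$, where $\M$ is a simply
connected symmetric space without Euclidean factor. The $\R^{n_0}$-component of a
wave map solves the linear wave equation. For the $\M$-component we proceed in
two steps.
\begin{itemize}
\item We steer any forward regular state close to a constant
(Theorem~\ref{thm:approx}, proved in Section~\ref{sec:approx}).
\item We prove local exact controllability near constants, and transfer the
resulting trajectory to the torus (Section~\ref{sec:exact}).
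\end{itemize}

\medskip
\noindent\textbf{Global approximate controllability.}
The first step takes place in Minkowski space.

\begin{theorem}\label{thm:approx}
Let $\Omega\subset\R^d$, $d\ge2$, be bounded, open and convex. Let
$\K\subset\Omega$ be compact, $\rho(x):=\dist(x,\R^d\setminus\K)$, and
$T_1>\diam\Omega$. Let $\psi$ be a smooth $\M$-valued wave map on a neighborhood
of $\{x\in\overline\Omega,\ 0\le t\le\rho(x)\}$ in $\R^{1+d}$. For any $p\in\M$,
$m\in\mathbb N$ and $\delta>0$ there is a smooth $\M$-valued map $\phi$, defined
near $[0,T_1]\times\overline\Omega$, such that
\begin{itemize}
\item[(a)] $\phi=\psi$ near $\{0\}\times\overline\Omega$;
\item[(b)] $\W(\phi)=0$ on $[0,T_1]\times\K$ and near
$\{T_1\}\times\overline\Omega$;
\item[(c)] $\|\phi[T_1]-(p,0)\|_{C^m(\overline\Omega)}<\delta$.
\end{itemize}
\end{theorem}

The idea is to send very thin pulses of large amplitude along a converging light
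cone. On its own time scale, such a pulse moves each point of a null generator
with velocity $r^{-(d-1)/2}P$, where $r$ is the distance to the axis of the cone
and $P$ is a parallel vector field of our choice. This is a control system
without drift, with finitely many inputs on each generator. Because the target is
curved, the corresponding vector fields do not commute. Because $d\ge2$, the
factor $r^{-(d-1)/2}$ takes different values at different points. We show that
these two facts make the Lie algebra of the system dense in the space of all
deformations of the generator. One pulse can therefore replace the trace of the
solution on the cone by any other trace, up to an arbitrarily small error.

\medskip
\noindent\textbf{Origin of the ideas.}
Large pulses on thin null layers are familiar from the work of Christodoulou
\cite{Ch} and of Luk and Rodnianski \cite{LR}. Modifying solutions along null
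hypersurfaces is the subject of characteristic gluing \cite{Ar,ACR}. The equation
governing our pulses is a limiting form of the Ernst equation. Its algebra of
hidden symmetries goes back to Geroch \cite{Ge}, and the linear system with a
variable spectral parameter to Belinskii and Zakharov \cite{BZ} and Maison
\cite{Ma}. Our density statement is in the spirit of the transitivity theorem of
Hauser and Ernst \cite{HE}; we prove it directly. Lie brackets were used to
control nonlinear PDEs by Agrachev and Sarychev \cite{AS}, and approximate
Chow--Rashevskii theorems in Banach spaces can be found in \cite{KL}.

\subsection{Some comments on global results}
The regularity condition is a real restriction. Let $d=3$, $\N=\Sp^3$, and let
$K$ be a ball of radius $R$. Take a state that agrees near $K$ with the data of
Shatah's solution \cite{Sh}, blowing up at the center of $K$ at time $T_*>0$.
This state is forward regular exactly when $T_*>R$. It is always backward
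regular, so Theorem~\ref{thm:main} also shows that a control can create
singularities.

Two distinct constant states cannot be joined in time $T<2\max\varrho$. When $K$
is a ball, the bound $3D$ is therefore optimal up to the factor $3$.

The theorem concerns smooth states, and it gives no bound on the cost of the
control. We do not treat general targets. Beyond the splitting of the universal
cover, symmetry enters only through Proposition~\ref{prop:pulse}. Nor do we treat
all sets $\omega$ satisfying the geometric control condition of \cite{BLR}.
Hypothesis \textbf{(L)} ensures that the error made by a pulse cannot travel
around the torus and meet that pulse again.

\section{Global approximate controllability}\label{sec:approx}

In this section all maps take values in $\M$, which is embedded as a closed
submanifold of $\R^L$. We write $\mathcal C:=[0,T_1]\times\overline\Omega$.

\subsection{Strategy of the approximate controllability}
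We start from an arbitrary smooth path, which requires a force inside $\K$, and
we remove this force piece by piece.

\begin{prop}[Removing a force]\label{prop:remove}
Let $x_0\in\K$ and $\rho(x_0)<t_0<\rho(x_0)+T_1-\diam\Omega$. There is
$\chi\in C_c^\infty(\R^{1+d})$, equal to $1$ near $(t_0,x_0)$, with the following
property. For every smooth map $\Phi:\R^{1+d}\to\M$ there are smooth maps
$\phi_n$, defined near $\mathcal C$, such that
\[
 \W(\phi_n)=\Pi(\phi_n)\big((1-\chi)\W(\Phi)+f_n\big),
\]
where $f_n$ vanishes on $\R\times\K$ and near $\{T_1\}\times\overline\Omega$.
Moreover, $\phi_n=\Phi$ near $\{0\}\times\overline\Omega$, and $\phi_n\to\Phi$ in
$C^\infty$ near $\{T_1\}\times\overline\Omega$.
\end{prop}

The function $\chi$ does not depend on $\Phi$. The proof rests on the
controllability of the equation that governs a thin pulse.

\begin{prop}[Controllability of the pulse equation]\label{prop:pulse}
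Let $I=[v_0,v_1]$ and $v_a\in(v_0,v_1)$. Let $w\in C^\infty(I)$ satisfy $w=0$ on
$[v_0,v_a]$ and $w'>0$ on $(v_a,v_1]$. Let $Y\subset\Sp^{d-1}$ be a small open
cap. Suppose that two smooth maps $c_0,c_1:I\times\Sp^{d-1}\to\M$ agree outside a
compact subset of $(v_a,v_1]\times Y$.

For any $m$ and $\delta>0$ there are a smooth map $\Psi(s,v,y)$ on
$[0,1]\times I\times\Sp^{d-1}$ and a smooth vector field $P$ along $\Psi$ such
that
\[
 \partial_s\Psi=w(v)P,\qquad D_vP=0,\qquad \Psi(0)=c_0,\qquad
 \|\Psi(1)-c_1\|_{C^m}<\delta .
\]
The field $P$ has compact support in $(0,1)\times I\times Y$.
\end{prop}

We first deduce Theorem~\ref{thm:approx} from Proposition~\ref{prop:remove}.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Choose $0<\delta_1<T_1-\diam\Omega$ so small that $\psi$ is defined for
$-\delta_1<t<\rho(x)+\delta_1$ and $x$ in a convex neighborhood of
$\overline\Omega$. Take a smooth $\tilde\rho$ with
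$|\tilde\rho-\rho|<\delta_1/10$, and put $s=(t-\tilde\rho(x))/\delta_1$. Let
$\alpha_1$ and $\alpha_2$ be smooth functions that decrease from $1$ to $0$
inside $(0.2,0.4)$ and $(0.4,0.6)$ respectively. Fix $x_1\in\Omega$, and set
\[
 \Phi(t,x)=\psi\big(\alpha_1(s)t,\ x_1+\alpha_2(s)(x-x_1)\big)
 \qquad\text{for } s\le0.6 .
\]
For $s\ge0.6$ let $\Phi$ be a smooth function of $s$ alone, equal to
$\psi(0,x_1)$ near $s=0.6$ and to $p$ for $s\ge0.8$. Then $\Phi=\psi$ near
$\{0\}\times\overline\Omega$ and $\Phi=p$ near $\{T_1\}\times\overline\Omega$. On
$[0,T_1]\times\K$, the force $\W(\Phi)$ vanishes outside the compact set
\[
 \{x\in\K,\ \ \rho(x)+0.1\,\delta_1\le t\le\rho(x)+0.9\,\delta_1\}.
\]

Proposition~\ref{prop:remove} applies at every point of this set. We obtain
finitely many functions $\chi_1,\dots,\chi_J$ such that the sets $\{\chi_i=1\}$
cover it. Apply the proposition $J$ times in succession. Before each application,
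extend the current map to $\R^{1+d}$ by composing it with a smooth map into its
domain that is the identity near $\mathcal C$. At each application, take $n$ so
large that the Cauchy data at time $T_1$ change by less than $\delta/J$ in
$C^m(\overline\Omega)$.

The $i$-th step removes the force on $\{\chi_i=1\}\cap([0,T_1]\times\K)$. It
creates no force at a point of $[0,T_1]\times\K$, or near
$\{T_1\}\times\overline\Omega$, where there was none. The last map satisfies
(a)--(c).
\end{proof}

\subsection{Some preliminaries}

\subsubsection{Null coordinates}
Given $x_*\in\R^d$, put
\[
 r=|x-x_*|,\qquad y=\frac{x-x_*}{r}\in\Sp^{d-1},\qquad u=t+r,\qquad v=t-r .
\]
The level sets of $u$ are converging light cones, and $v$ increases toward the
future along their generators. Let $\Gamma_{ij}=y_i\partial_j-y_j\partial_i$ be
the rotation fields. Then
\begin{equation}\label{eq:null}
 -\tfrac14\W(\phi)=D_v\partial_u\phi-\frac{d-1}{4r}(\partial_u\phi-\partial_v\phi)
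 -\frac1{4r^2}\Big(\Delta_y\phi-\sum_{i<j}B(\phi)(\Gamma_{ij}\phi,\Gamma_{ij}\phi)\Big),
\end{equation}
where $D_v\partial_u\phi=\partial_u\partial_v\phi-B(\phi)(\partial_u\phi,\partial_v\phi)$.

We regard $\W(\phi)=\Pi(\phi)F$ as a system for $\R^L$-valued functions by
setting $B=D^2\pi$ and $\Pi=D\pi$, where $\pi$ is a smooth map of $\R^L$ equal to
the nearest point projection near $\M$. For a smooth solution near $\M$, the
function $e=\phi-\pi(\phi)$ satisfies $|\Box e|\lesssim|e|+|\partial e|$. By
uniqueness, the solutions below, whose data lie in $\M$, take values in $\M$.

\subsubsection{Basic estimates}
Let $I=[v_0,v_1]$ and $\Sigma=I\times\Sp^{d-1}$. On $[0,s_1]\times\Sigma$,
consider equations of the form
\begin{equation}\label{eq:goursat}
 \partial_s\partial_v\phi-\eps\kappa(s,v)\Delta_y\phi
 =\mathcal F(s,v,y,\phi,\DD\phi,\partial_s\phi),\qquad
 \DD=(\partial_v,\sqrt\eps\,\Gamma_{ij}).
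\end{equation}
Here $0<\eps\le1$, $\kappa>0$, and $\mathcal F$ is smooth and affine in its last
argument. By \eqref{eq:null}, the forced wave maps equation has this form in the
variable $s=(u-\text{const})/\eps$.

\begin{lemma}\label{lem:stab}
Consider a sequence of equations \eqref{eq:goursat}, indexed by $n$. Assume that
$s_1$ and $1/\kappa$ are bounded, and that $\kappa$, $\mathcal F$ and each of
their derivatives are bounded on bounded sets, all uniformly in $n$. Let $\Psi_n$
be bounded in every $C^k$, and let it solve the $n$-th equation up to an error
$\mathcal R_n$ that tends to $0$ in $L^2_sH^k(\Sigma)$ for every $k$. Let
$\xi_n^0\to0$ in $C^\infty(\Sigma)$. Assume that $\mathcal R_n$ and $\xi_n^0$
vanish near $v=v_0$.

Then, for large $n$, there is a unique smooth solution $\phi_n$ with
$\phi_n=\Psi_n+\xi_n^0$ at $s=0$ and $\phi_n=\Psi_n$ near $v=v_0$. For every $k$,
\[
 \sup_s\|\phi_n(s)-\Psi_n(s)\|_{C^k(\Sigma)}\to0 .
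\]
\end{lemma}

\begin{proof}
We drop the index $n$. Let $\xi$ vanish near $v=v_0$, and put
$H=\partial_s\partial_v\xi-\eps\kappa\Delta_y\xi$ and $\varpi=e^{-\gamma(s+v)}$.
Modulo a divergence in $y$,
\begin{align*}
 2\varpi H\cdot(\xi_s+\xi_v)
 ={}&\partial_s\big[\varpi(|\xi_v|^2+\eps\kappa|\nabla_y\xi|^2)\big]
 +\partial_v\big[\varpi(|\xi_s|^2+\eps\kappa|\nabla_y\xi|^2)\big]\\
 &+\gamma\varpi\big(|\xi_s|^2+|\xi_v|^2+2\eps\kappa|\nabla_y\xi|^2\big)
 -\eps\varpi(\kappa_s+\kappa_v)|\nabla_y\xi|^2 .
\end{align*}
The flux through $v=v_1$ is non-negative. So for large $\gamma$, uniformly in
$\gamma$ and $\eps$,
\begin{equation}\label{eq:energy}
 \sup_s\int_\Sigma\varpi|\DD\xi|^2+\gamma\iint\varpi(|\DD\xi|^2+|\xi_s|^2)
 \lesssim\int_{s=0}\varpi|\DD\xi|^2+\gamma^{-1}\iint\varpi|H|^2 .
\end{equation}
Also $\int_I\varpi|\xi|^2\lesssim\int_I\varpi|\xi_v|^2$.

Apply \eqref{eq:energy} to the derivatives of $\xi$ of order at most $k$ with
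respect to $\partial_v$ and $\Gamma_{ij}$. The commutators with
$\eps\kappa\Delta_y$ involve at most $k$ derivatives of $\DD\xi$. They are
absorbed for large $\gamma$, as are linear terms in $(\xi,\DD\xi,\xi_s)$ with
smooth bounded coefficients. If $\mathcal L$ is the linearization of
\eqref{eq:goursat} at $\Psi$, we obtain
\begin{equation}\label{eq:lin}
 \|\xi\|_k:=\|(\xi,\DD\xi)\|_{L^\infty_sH^k}+\|\xi_s\|_{L^2_sH^k}
 \le C_k\big(\|\xi(0)\|_{H^{k+1}}+\|\mathcal L\xi\|_{L^2_sH^k}\big).
\end{equation}
The linear problem is solvable in this norm. Indeed, for the principal part each
spherical harmonic solves a Goursat problem in two variables, and the lower order
terms are added by iteration in the weighted norm.

The difference $\xi=\phi-\Psi$ must solve
$\mathcal L\xi=\mathcal Q(\xi)-\mathcal R$. Here $\mathcal Q$ vanishes to second
order in $(\xi,\DD\xi,\xi_s)$ and is affine in $\xi_s$. For $k>d$ the space
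$H^k(\Sigma)$ is an algebra, so on the unit ball
\[
 \|\mathcal Q(\xi)-\mathcal Q(\tilde\xi)\|_{L^2_sH^k}
 \le C_k(\|\xi\|_k+\|\tilde\xi\|_k)\,\|\xi-\tilde\xi\|_k .
\]
By \eqref{eq:lin} and the contraction principle, a solution exists for large $n$,
and $\|\xi_n\|_k\to0$ for each $k$. Uniqueness follows from \eqref{eq:energy}.

Regularity persists in the usual way. If $\|\xi\|_k<\infty$ with $k>d$, then the
difference quotients in $(v,y)$ of the derivatives of order $k$ solve a linear
system with source bounded in $L^2$. The coefficient of $\partial_s$ is bounded,
and the other lower order coefficients lie in $L^2_sL^\infty$. So
\eqref{eq:energy} and Gronwall's inequality give $\|\xi\|_{k+1}<\infty$. Finally,
\eqref{eq:goursat} is a linear differential equation in $v$ for $\partial_s\phi$,
with known data at $v_0$. This gives all derivatives in $s$.
\end{proof}

The last observation will be used twice more, so we record it.
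\begin{itemize}
\item[$(*)$] For a solution of the forced wave maps equation that is prescribed
near $v=v_0$, every derivative $\partial_u^j\phi$ on a cone $\{u=\text{const}\}$
is determined by the trace of $\phi$ on that cone. It depends continuously on the
trace in $C^\infty(\Sigma)$.
\end{itemize}

\subsection{Proof of Proposition~\ref{prop:pulse}}
Write $\M=\mathbf G/\mathbf K$, where $\mathbf G$ is the identity component of
the isometry group and $\mathbf K$ fixes a point $o$. Let $\gG=\gk\oplus\gp$ be
the Cartan decomposition, with $\gp=T_o\M$. We use the following standard facts
\cite{He}. Since $\M$ has no Euclidean factor, $[\gp,\gp]=\gk$ and
$[\gk,\gp]=\gp$. The algebra $\gk$ acts skew-symmetrically on $\gp$. If a curve
$g(v)$ in $\mathbf G$ satisfies $g^{-1}g'\in\gp$, then $g_*e$ is parallel along
$g\cdot o$ for each $e\in\gp$, and every curve in $\M$ has such lifts. Primes
denote derivatives in $v$.

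\medskip
\noindent\emph{Step 1: Reduction to a polynomial control system.}
Choose a smooth $g_0:\overline Y\to\mathbf G$ with $g_0(y)\cdot o=c_0(v_0,y)$.
For $\tau:I\times\overline Y\to\gp$, let $g$ solve $g^{-1}g'=\tau$ with
$g(v_0)=g_0$, and put $c_\tau=g\cdot o$. The map $\tau\mapsto c_\tau$ is
continuous in $C^m$. We have $c_0=c_{\tau_0}$ and $c_1=c_{\tau_1}$ for smooth
$\tau_0,\tau_1$, and $\tau_1-\tau_0\in C_c^\infty((v_a,v_1]\times Y)$. Let $E$ be
the closure of $C_c^\infty((v_a,v_1]\times Y;\gp)$ in $C^m(I\times\overline Y)$.
It contains every $C^m$ function that vanishes for $v\le v_a$ and for $y$ outside
a compact subset of $Y$.

For a $\gp$-valued $W$ with $W(v_0)=0$, define
\[
 A_W:=-\int_{v_0}^v[\tau,W]\in\gk,\qquad \Lambda_\tau W:=W'+[\tau,A_W]\in\gp .
\]
Equivalently, $\Xi=W+A_W$ is the solution of
\begin{equation}\label{eq:Xi}
 \Xi'+[\tau,\Xi]=\Lambda_\tau W,\qquad \Xi(v_0)=0 .
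\end{equation}
For $h\in C_c^\infty(Y;\gp)$, consider the vector field
\[
 X_h(\tau):=\Lambda_\tau(wh)=w'h+[\tau,A_{wh}]
\]
on the affine Banach space $\tau_0+E$. It is a quadratic polynomial in $\tau$.
Along its flow $|\tau|$ grows at most linearly, because $A_{wh}\in\gk$. The
derivatives of $\tau$ then obey linear equations. Hence the flow is complete and
preserves smoothness.

If $\partial_s\tau=X_h(\tau)$, then $g^{-1}\partial_sg$ solves \eqref{eq:Xi} with
$W=wh$. Therefore $\partial_sc_\tau=wP$, where $P=g_*h$ is parallel in $v$. A
finite concatenation of such flows, each reparametrized to be stationary near its
endpoints, gives a map $\Psi$ of the required form; we set $\Psi=c_0$ for
$y\notin Y$. It remains to prove that the orbit of $\tau_0$ under these flows is
dense in $\tau_0+E$.

\medskip
\noindent\emph{Step 2: The Lie brackets.}
The fields $X_h$ act separately for each $y$. We therefore fix $y$ and compute
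with the fields $X_e=\Lambda_\tau(we)$, $e\in\gp$.

Let $V_i=\Lambda_\tau W_i$, $i=1,2$, be two vector fields, with $W_i$ depending
on $\tau$. Put $\Xi_i=W_i+A_{W_i}$, and write $\partial_V$ for the derivative
with respect to $\tau$ in the direction $V$. Since
$\partial_v+\operatorname{ad}\tau$ is a derivation, \eqref{eq:Xi} gives
\[
 [V_1,V_2]:=\partial_{V_1}V_2-\partial_{V_2}V_1
 =(\partial_v+\operatorname{ad}\tau)
 \big(\partial_{V_1}\Xi_2-\partial_{V_2}\Xi_1+[\Xi_1,\Xi_2]\big).
\]
The left side lies in $\gp$. Thus $[V_1,V_2]=\Lambda_\tau W$, where $W$ is the
$\gp$-part of the last parenthesis:
\begin{equation}\label{eq:bracket}
 W=\partial_{V_1}W_2-\partial_{V_2}W_1+[W_1,A_{W_2}]+[A_{W_1},W_2].
\end{equation}

For small $z\in\C$, put $\beta=\sqrt{1+z^2w^2}$ and $\lambda=zw/\beta$. For
$\xi\in\gG$, let $Z^\xi$ solve
\begin{equation}\label{eq:lax}
 Z'+\lambda[\tau,Z]=0,\qquad Z(v_0)=\xi .
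\end{equation}
Define
\[
 W^\xi:=\lambda Z^\xi_\gp,\qquad
 V^\xi:=\Lambda_\tau W^\xi=\sum_{n\ge1}z^nV_n^\xi .
\]
Then $A_{W^\xi}=Z^\xi_\gk-\xi_\gk$ and $V_1^\xi=X_{\xi_\gp}$.

Let $e\in\gp$ and $z\ne0$. Set $A=A_{we}$ and $S=A+z^{-1}\beta e$. From
$z^{-1}\beta'=\lambda w'$ and $z^{-1}\lambda\beta=w$ we get
\[
 S'+\lambda[\tau,S]=\lambda X_e,\qquad S(v_0)=z^{-1}e .
\]
Differentiating \eqref{eq:lax} in the direction $X_e$, we conclude that
\[
 \partial_{X_e}Z^\xi=-[S,Z^\xi]+z^{-1}Z^{[e,\xi]} ,
\]
since both sides solve $U'+\lambda[\tau,U]=-\lambda[X_e,Z^\xi]$ with $U(v_0)=0$.
By \eqref{eq:bracket}, the bracket $[X_e,V^\xi]$ corresponds to
\begin{align*}
 W&=\lambda\big(-[A,Z^\xi_\gp]-z^{-1}\beta[e,Z^\xi_\gk]+z^{-1}Z_\gp^{[e,\xi]}\big)
 +w[e,Z^\xi_\gk-\xi_\gk]+\lambda[A,Z^\xi_\gp]\\
 &=z^{-1}W^{[e,\xi]}-w[e,\xi_\gk].
\end{align*}
Comparing powers of $z$ yields
\begin{equation}\label{eq:ladder}
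 [X_e,V_n^\xi]=V_{n+1}^{[e,\xi]},\qquad n\ge1 .
\end{equation}

Let $\mathfrak L$ be the Lie algebra generated by the fields $X_h$. Since
$[\gp,\gG]=\gG$, induction on \eqref{eq:ladder} shows that
\begin{equation}\label{eq:inL}
 h(y)V_n^\xi\in\mathfrak L\qquad
 \text{for all } n\ge1,\ \xi\in\gG,\ h\in C_c^\infty(Y;\R).
\end{equation}
Here we use that $[h_1V_1,h_2V_2]=h_1h_2[V_1,V_2]$, and that $h=h\tilde h$ when
$\tilde h=1$ on $\supp h$.

\medskip
\noindent\emph{Step 3: The space $\mathfrak L(\tau)$ is dense in $E$ for every
$\tau\in\tau_0+E$.}
Note that $\tau$ is now only of class $C^m$. Let $\mu\in E^*$ annihilate
$\mathfrak L(\tau)$. We must show that $\mu=0$. Complexify all spaces, fix
$h\in C_c^\infty(Y;\R)$, and define
\[
 \nu(P):=\mu\big(h\,\Lambda_\tau(wP)\big)
 \qquad\text{for $\gp$-valued $P$ with } P,P'\in C^m(I\times\overline Y).
\]
Put $\sigma=w^2$. For $\zeta\notin[-\sigma(v_1),0]$, consider the system
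\begin{equation}\label{eq:PQ}
 (\sigma+\zeta)P'+\tfrac12\sigma'P+w[\tau,Q]=\alpha,\qquad Q'+w[\tau,P]=\gamma ,
\end{equation}
where $P,\alpha$ are $\gp$-valued and $Q,\gamma$ are $\gk$-valued.

The substitution $\zeta=z^{-2}$, $P=zZ_\gp/\beta$, $Q=Z_\gk$ turns
\eqref{eq:lax} into \eqref{eq:PQ} with $\alpha=\gamma=0$, and it gives
$W^\xi=wP$. By \eqref{eq:inL}, we have $\nu(P)=0$ for every solution of the
homogeneous system when $|\zeta|$ is large. This includes solutions whose data at
$v_0$ are $C^m$ functions of $y$, by linearity and approximation. By analytic
continuation, the same holds for all $\zeta\notin[-\sigma(v_1),0]$. Consequently,
for $\alpha,\gamma\in C^m$, the number
\[
 U_\zeta(\alpha,\gamma):=\nu(P),\qquad
 (P,Q)\ \text{any solution of \eqref{eq:PQ}},
\]
does not depend on the choice of solution, and it is holomorphic in $\zeta$.

Fix $v_*\in(v_a,v_1)$. In the rest of this step, all sources and test functions
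vanish for $v\le v_*$.

\smallskip
\noindent\textbf{1)} \emph{Localization in $\zeta$.} Suppose that
$(\alpha,\gamma)$ is supported in $v\in[v^-,v^+]\subset[v_*,v_1]$, and put
$\mathcal J=[-\sigma(v^+),-\sigma(v^-)]$. We claim that $U_\zeta(\alpha,\gamma)$
extends holomorphically to $\C\setminus\mathcal J$, and that
\begin{equation}\label{eq:poly}
 |U_\zeta(\alpha,\gamma)|\le C_0\,\dist(\zeta,\mathcal J)^{-C_0}\,
 \|(\alpha,\gamma)\|_{C^m}\qquad\text{if }\dist(\zeta,\mathcal J)\le1 ,
\end{equation}
with $C_0$ independent of $v^\pm$.

The solution that vanishes for $v\le v^-$ is defined and holomorphic for
$\zeta\notin[-\sigma(v_1),-\sigma(v^-)]$. The solution that vanishes for
$v\ge v^+$ is defined and holomorphic for $\zeta\notin[-\sigma(v^+),0]$. Both
give the value $U_\zeta$ on the common domain, which proves the extension.

For the bound, use the first solution if
$\operatorname{Re}\zeta\ge-\sigma(v^+)$, and the second otherwise. On the
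interval where the equation has to be solved,
$|\sigma+\zeta|\ge\dist(\zeta,\mathcal J)$. Since $\sigma'>0$ on $(v_a,v_1]$ and
$v^+\ge v_*>v_a$, on that interval we also have
\[
 \int\frac{dv}{|\sigma+\zeta|}\lesssim1+|\log\dist(\zeta,\mathcal J)| .
\]
Gronwall's inequality bounds the propagator by a negative power of
$\dist(\zeta,\mathcal J)$. Each of the finitely many derivatives in $(v,y)$ costs
a further power. This proves \eqref{eq:poly}.

\smallskip
\noindent\textbf{2)} \emph{High moments vanish.} Integrating over a large circle,
define the continuous functionals
\[
 \ell_j(\alpha):=\oint U_\zeta\big((\sigma+\zeta)^j\alpha,0\big)\,d\zeta,\qquad
 k_j(\gamma):=\oint U_\zeta\big(0,(\sigma+\zeta)^j\gamma\big)\,d\zeta .
\]
Use a partition of unity in $v$ to cut $\alpha$ into $O(1/\eta)$ pieces
$\alpha_i$, each supported in an interval of length $\eta$. For each piece,
shrink the contour to a circle of radius comparable to $\eta$, at distance
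$\gtrsim\eta$ from the corresponding interval $\mathcal J$. On this circle
\[
 \|(\sigma+\zeta)^j\alpha_i\|_{C^m}\lesssim_j\eta^{j-m}\|\alpha\|_{C^m}.
\]
By \eqref{eq:poly}, $|\ell_j(\alpha)|\lesssim_j\eta^{j-m-C_0}\|\alpha\|_{C^m}$.
The same argument applies to $k_j$. Letting $\eta\to0$, we get $\ell_j=k_j=0$ for
$j>m+C_0$.

\smallskip
\noindent\textbf{3)} \emph{Descent.} Let $P_0,Q_0$ be smooth. Insert into
\eqref{eq:PQ} first the pair $(0,(\sigma+\zeta)^{j+1}Q_0)$, and then the pair
$((\sigma+\zeta)^jP_0,0)$. In both cases $U_\zeta$ of the resulting source equals
$\nu(P)$, which is a polynomial in $\zeta$. Its contour integral vanishes, so
\begin{align*}
 \ell_{j+1}(w[\tau,Q_0])+k_{j+1}(Q_0')+(j+1)\,k_j(\sigma'Q_0)&=0,\\
 \ell_{j+1}(P_0')+k_j(w[\tau,P_0])+(j+\tfrac12)\,\ell_j(\sigma'P_0)&=0 .
\end{align*}
Since $\sigma'>0$ on $[v_*,v_1]$, the equalities $\ell_{j+1}=k_{j+1}=0$ imply
first $k_j=0$ and then $\ell_j=0$. We conclude that $\ell_0=0$.

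\smallskip
As $\zeta\to\infty$, the solution of \eqref{eq:PQ} with $\gamma=0$ and zero data
at $v_0$ satisfies $P'=\zeta^{-1}\alpha+O(\zeta^{-2})$ in $C^m$. Thus
$\ell_0(\alpha)=2\pi i\,\nu(\int_{v_0}^v\alpha)$. Hence $\nu(P)=0$ whenever $P$
vanishes for $v\le v_*$.

Now let $\varphi\in C_c^\infty((v_a,v_1]\times Y;\gp)$. Choose $v_*$ so that
$\varphi$ vanishes for $v\le v_*$, and choose $h$ with $h\varphi=\varphi$. The
Volterra equation $\Lambda_\tau W=\varphi$ has a solution with $W,W'\in C^m$ that
vanishes for $v\le v_*$. Therefore $\mu(\varphi)=\nu(W/w)=0$. So $\mu=0$, and the
Hahn--Banach theorem completes this step.

\medskip
\noindent\emph{Step 4: Density of the orbit.}
Let $\mathcal O\subset\tau_0+E$ be the closure of the orbit of $\tau_0$. It is
invariant under the flows of the $X_h$. If $V$ is an iterated bracket of length
$n$, the corresponding iterated commutator of flows at time $s$ is
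$\tau\mapsto\tau+s^nV(\tau)+O(s^{n+1})$, locally uniformly in $\tau$. Composing
such maps, we find for all $V\in\mathfrak L$ and $\tau\in\mathcal O$ points
\[
 \tau(s)=\tau+sV(\tau)+o(s)\in\mathcal O,\qquad s\downarrow0 .
\]
By Ekeland's variational principle \cite{Ek}, there is $\tau\in\mathcal O$ such
that
\[
 \|\tilde\tau-\tau_1\|\ge\|\tau-\tau_1\|-\tfrac12\|\tilde\tau-\tau\|
 \qquad\text{for all }\tilde\tau\in\mathcal O .
\]
Suppose that $b:=\|\tau-\tau_1\|>0$. By Step 3 there is $V\in\mathfrak L$ with
$\|V(\tau)-(\tau_1-\tau)\|\le b/10$. Taking $\tilde\tau=\tau(s)$, we obtain
$b-0.9\,sb\ge b-0.55\,sb-o(s)$, which is false for small $s$. Hence
$\tau_1\in\mathcal O$, and Proposition~\ref{prop:pulse} is proved. \qed

\subsection{Proof of Proposition~\ref{prop:remove}}\;

\noindent\emph{Step 1: Choice of the cones.}
Pick $z\in\Omega\setminus\K$ with $|x_0-z|<t_0$, and put $t_z=t_0-|x_0-z|$. Since
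$|x_0-z|\ge\rho(x_0)$, we have $0<t_z<T_1-\diam\Omega$. Fix $R>T_1+\diam\Omega$,
and use the null coordinates centered at
\[
 x_*=z+R\,\frac{x_0-z}{|x_0-z|}.
\]
The points $(t_z,z)$ and $(t_0,x_0)$ lie, in this order, on one generator of the
cone $u=t_z+R$. On $\{T_1\}\times\overline\Omega$ we have
$u\ge T_1+R-\diam\Omega>t_z+R$. On $\mathcal C$ we have $v<0$. Choose
$I=[v_0,v_1]\subset(-\infty,0)$ containing $v(\mathcal C)$ in its interior, and
choose $u_{\max}>\max_{\mathcal C}u$.

Next take a small box $\mathcal B=[u_-,u_+]\times[v_a,v_b]\times\overline Y$
containing $(t_z,z)$ in its interior, with $Y$ an open cap. We may assume that
\[
 \mathcal B\subset\{t>0,\ x\notin\K\},\qquad v_0<v_a,\qquad v_b<v(t_0,x_0),\qquad
 0<u_-<u_+<\min_{\{T_1\}\times\overline\Omega}u .
\]
In particular $r=(u-v)/2>0$ on $[u_-,u_{\max}]\times\Sigma$. Let
$\chi\in C_c^\infty\big((u_-,u_+)\times(v_b,v_1)\times Y\big)$ be equal to $1$
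near $(t_0,x_0)$. Its support lies in $\{t>0\}$. None of these choices involves
$\Phi$.

Given $\Phi$, put $F=(1-\chi)\W(\Phi)$. We shall solve
\begin{equation}\label{eq:aim}
 \W(\phi)=\Pi(\phi)(F+f),\qquad \supp f\subset\mathcal B,\qquad
 \phi=\Phi\ \text{ on } \{u=u_-\}\text{ and near }\{v=v_0\}.
\end{equation}
We write $\phi(u)$ for the trace of $\phi$ on $\{u\}\times\Sigma$.

\medskip
\noindent\emph{Step 2: Thin slabs.}
Divide $[u_-,u_+]$ by points $u_-=u_0<\dots<u_N=u_+$ into intervals of equal
length $\eta$. On $[u_j,u_{j+1}]\times\Sigma$, the map $\Phi$ solves
$\W(\phi)=\Pi(\phi)F$ up to the error $\chi\W(\Phi)$. This error is
$O(\eta^{1/2})$ in every $L^2_uH^k(\Sigma)$. By Lemma~\ref{lem:stab} with
$\eps=1$, if $\eta$ is small then on each slab there is a smooth solution
$\psi_j$ of $\W(\psi_j)=\Pi(\psi_j)F$ with $\psi_j=\Phi$ on $\{u=u_j\}$ and near
$\{v=v_0\}$.

By finite speed of propagation, $\psi_j=\Phi$ outside the causal future of
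$\supp\chi\cap\{u\ge u_j\}$. Along future causal curves, $u$ and $v$ are
non-decreasing and $r^2|dy|^2\le du\,dv$. Within one slab, $y$ therefore varies
by $O(\eta^{1/2})$. We fix $\eta$ so small that, for every $j$,
\begin{equation}\label{eq:supp}
 \psi_j(u_{j+1})=\Phi(u_{j+1})\quad
 \text{outside a compact subset of }(v_a,v_1]\times Y .
\end{equation}

\medskip
\noindent\emph{Step 3: One pulse for each slab.}
We prove the following statement by induction on $j$.
\begin{itemize}
\item[$(\mathrm H_j)$] There are smooth controls $f_n$, supported in
$\mathcal B\cap\{u_-<u<u_j\}$, and smooth solutions $\phi_n$ of \eqref{eq:aim} on
$[u_-,u_j]\times\Sigma$, such that $\phi_n(u_j)\to\Phi(u_j)$ in
$C^\infty(\Sigma)$.
\end{itemize}
The statement $(\mathrm H_0)$ is trivial. Assume $(\mathrm H_j)$. By
Lemma~\ref{lem:stab}, for large $n$ the solution $\phi_n$ continues up to
$u_{j+1}$ with no further control. Moreover $\phi_n(u)-\psi_j(u)\to0$ in
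$C^\infty(\Sigma)$, uniformly for $u\in[u_j,u_{j+1}]$.

Let $\vartheta$ be a smooth function with $\vartheta=0$ for $v\le v_a$,
$\vartheta'>0$ on $(v_a,v_b)$, and $\vartheta=1$ for $v\ge v_b$. Put
\[
 r_1(v)=\tfrac12(u_{j+1}-v),\qquad w=\vartheta\,r_1^{-(d-1)/2}.
\]
Since $d\ge2$, we have $w'>0$ on $(v_a,v_1]$. Fix $m$ and $\delta$. In view of
\eqref{eq:supp}, Proposition~\ref{prop:pulse} applies to $c_0=\psi_j(u_{j+1})$
and $c_1=\Phi(u_{j+1})$. The resulting map $\Psi$ satisfies
$D_v\partial_s\Psi=w'P$, that is,
\begin{equation}\label{eq:pulse}
 D_v\partial_s\Psi-\frac{d-1}{4r_1}\,\partial_s\Psi=G,\qquad
 G:=\vartheta'\,r_1^{-(d-1)/2}P .
\end{equation}
The function $G$ has compact support in $(0,1)\times[v_a,v_b]\times Y$.

Take any sequence $\eps=\eps_n\to0$. In the layer $u_{j+1}-\eps\le u\le u_{j+1}$,
write $u=u_{j+1}+\eps(s-1)$ and switch on the control $f=-4\eps^{-1}G$. It is
smooth and supported in $\mathcal B$. By \eqref{eq:null}, equation \eqref{eq:aim}
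becomes
\begin{align*}
 D_v\partial_s\phi-\frac{d-1}{4r}\,\partial_s\phi
 ={}&\Pi(\phi)G+\frac{\eps}{4r^2}
 \Big(\Delta_y\phi-\sum_{i<l}B(\phi)(\Gamma_{il}\phi,\Gamma_{il}\phi)\Big)\\
 &-\eps\,\frac{d-1}{4r}\,\partial_v\phi-\frac\eps4\,\Pi(\phi)F ,
\end{align*}
where $r=r_1+O(\eps)$. This has the form \eqref{eq:goursat}, with coefficients
bounded uniformly in $\eps$. By \eqref{eq:pulse}, the $\R^L$-valued function
\[
 \Psi_n:=\Psi(s)+\Phi(u)-\Phi(u_{j+1})
\]
solves it up to an error $O(\eps)$ in every $C^k$. Near $v=v_0$ we have
$\Psi_n=\Phi$, so the error vanishes there. Also
$\phi_n(u_{j+1}-\eps_n)-\Psi_n(0)\to0$ in $C^\infty(\Sigma)$.

For large $n$, Lemma~\ref{lem:stab} gives a solution in the layer that starts
from $\phi_n(u_{j+1}-\eps_n)$. We use it to redefine $\phi_n$ there. By $(*)$,
the pieces fit together smoothly. The new traces $\phi_n(u_{j+1})$ converge to
$\Psi(1)$, which is within $\delta$ of $\Phi(u_{j+1})$ in $C^m$. As $m$ and
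$\delta$ are arbitrary, a diagonal argument gives $(\mathrm H_{j+1})$.

\medskip
\noindent\emph{Step 4: Conclusion.}
For $u\ge u_+$ we have $F=\W(\Phi)$. By $(\mathrm H_N)$, Lemma~\ref{lem:stab} and
$(*)$, the solutions $\phi_n$ continue up to $u_{\max}$ for large $n$, and they
converge to $\Phi$ in $C^\infty([u_+,u_{\max}]\times\Sigma)$. This region is a
neighborhood of $\{T_1\}\times\overline\Omega$, and $f_n$ vanishes on it.

Finally, $\phi_n=\Phi$ outside the causal future of $\supp\chi\cup\supp f_n$,
which lies in $\{t>0,\ u>u_-\}$. Setting $\phi_n=\Phi$ for $u\le u_-$, we obtain
a smooth map near $\mathcal C$ with all the required properties. \qed

\section{Global exact controllability of wave maps}\label{sec:exact}

In the next two subsections, $\Omega_1\Subset\Omega$ are bounded open convex sets
in $\R^d$ and $T_1>\diam\Omega$. We fix $\varphi\in C_c^\infty(\Omega)$ equal to
$1$ on $\Omega_1$.

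\subsection{Controllability of the wave equation}
The linear result is classical. We give a construction based on plane waves, as
in \cite{LP}, because we need to know how it behaves under translations. For an
integer $m\ge0$, put
\[
 \mathcal H^m=H^{m+1}(\R^d)\times H^m(\R^d),\qquad
 \mathcal X^m=C([0,T_1];H^{m+1})\cap C^1([0,T_1];H^m).
\]

\begin{lemma}\label{lem:linear}
There is a linear map $\mathcal T:(\mathbf f,\mathbf g,H)\mapsto\xi$, bounded
from $\mathcal H^m\times\mathcal H^m\times L^1(0,T_1;H^m)$ to $\mathcal X^m$ for
every $m$, such that on $\Omega_1$
\[
 \Box\xi=H,\qquad \xi[0]=\mathbf f,\qquad \xi[T_1]=\mathbf g .
\]
The conjugate $\mathcal T_a$ of $\mathcal T$ by the translation $x\mapsto x+a$
depends smoothly on $a\in\R^d$ in operator norm.
\end{lemma}

\begin{proof}
Put $(f_0,f_1)=\varphi\mathbf f$. By Fourier inversion in polar coordinates, the
free wave with these data is $\int_{\Sp^{d-1}}h(\theta,x\cdot\theta-t)\,d\theta$,
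where
\[
 h(\theta,s)=\frac1{2(2\pi)^d}\int_\R e^{i\lambda s}|\lambda|^{d-1}
 \big(\hat f_0+i\lambda^{-1}\hat f_1\big)(\lambda\theta)\,d\lambda .
\]
The map $\mathbf f\mapsto h$ is bounded into
$L^2_\theta H_s^{m+1-(d-1)/2}$. This is Plancherel's theorem for $|\lambda|\ge1$.
For $|\lambda|\le1$ it follows from $d\ge2$ and the compact support of the data.

Let $\chi_0$ be smooth, equal to $1$ on $[0,\infty)$ and to $0$ on
$(-\infty,\diam\Omega-T_1]$. Set
$\chi(\theta,s)=\chi_0(s-\min_{x\in\overline\Omega}x\cdot\theta)$, and
\[
 \mathcal Z\mathbf f(t,x):=\varphi(x)\int_{\Sp^{d-1}}
 (\chi h)(\theta,x\cdot\theta-t)\,d\theta .
\]
Then $\mathcal Z:\mathcal H^m\to\mathcal X^m$ is bounded. For the high
frequencies of $\chi h$ this is again Plancherel's theorem, and the low
frequencies contribute a smooth function times $\varphi$. On $\Omega_1$, the
function $\mathcal Z\mathbf f$ is a free wave with data $\mathbf f$ at time $0$
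and zero data at time $T_1$.

Let $\mathcal Z^-$ be the time-reversed operator, and let $\xi^H$ solve
$\Box\xi^H=H$ on $\R^d$ with $\xi^H[0]=0$. Define
\[
 \mathcal T(\mathbf f,\mathbf g,H)
 =\xi^H+\mathcal Z\mathbf f+\mathcal Z^-\big(\mathbf g-\xi^H[T_1]\big).
\]
Conjugation by a translation only replaces $\varphi(x)$ by $\varphi(x+a)$ and
$\chi(\theta,s)$ by $\chi(\theta,s+a\cdot\theta)$. These multipliers depend
smoothly on $a$.
\end{proof}

\subsection{Local exact controllability}

\begin{lemma}\label{lem:local}
Let $p\in\M$, and let $m>d/2$ be an integer. There is $\delta>0$ such that any
two smooth states on $\overline\Omega$ that are within $\delta$ of $(p,0)$ in
$C^{m+1}(\overline\Omega)$ agree on $\Omega_1$ with the data, at times $0$ and
$T_1$, of a smooth wave map on $[0,T_1]\times\Omega_1$.
\end{lemma}

\begin{proof}
In a chart centered at $p$ the equation is $\Box\xi=\mathcal Q(\xi)$, where
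$\mathcal Q(\xi)$ is a quadratic form in $\partial\xi$ with coefficients
depending smoothly on $\xi$. The map $\mathcal Q$ is smooth from a neighborhood
of $0$ in $\mathcal X^m$ to $L^1H^m$, and it vanishes to second order at $0$.
Let $\mathbf f,\mathbf g$ be the two states, written in the chart and multiplied
by $\varphi$. For small $\delta$, the contraction principle gives a unique small
solution of
\[
 \xi=\mathcal T\big(\mathbf f,\mathbf g,\mathcal Q(\xi)\big).
\]

To see that $\xi$ is smooth we use Angenent's parameter trick \cite{An}. The
translate $\xi_a=\xi(\cdot,\cdot+a)$ is the small solution of
$\xi_a=\mathcal T_a(\mathbf f_a,\mathbf g_a,\mathcal Q(\xi_a))$, and this
equation depends smoothly on $a$. By the implicit function theorem,
$a\mapsto\xi_a\in\mathcal X^m$ is smooth. So all spatial derivatives of $\xi$ lie
in $\mathcal X^m$. On $\Omega_1$ the equation then gives all time derivatives.
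\end{proof}

\subsection{Global exact controllability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i). Then $\phi$ is a homotopy from $a_0$ to $b_0$. It is a wave map near
$(\{0,T\}\times\T^d)\cup([0,T]\times K)$. Since $\varrho\le D<T$, this set
contains $\mathcal D$ and its reflection under $t\mapsto T-t$. So (ii) holds.

Now assume (ii), and put $T_1=T/3$.

\medskip
\noindent\emph{Step 1: Lifting.}
Let $\psi^+$ be the wave map near $\mathcal D$ with $\psi^+[0]=\mathbf a$. Let
$\psi^-$ be the wave map near the reflected set with $\psi^-[T]=\mathbf b$. By
local existence and compactness, we may take their domains to be
$\{-\delta_0<t<\varrho(x)+\delta_0\}$ and its reflection, for some $\delta_0>0$.

Since $a_0$ and $b_0$ are homotopic, there is a smooth map
$\Theta:[0,T]\times\T^d\to\N$ equal to $\psi^+$ for $t$ near $0$ and to $\psi^-$
for $t$ near $T$. Lift it to
\[
 \widetilde\Theta:[0,T]\times\R^d\to\R^{n_0}\times\M .
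\]
The preimages in $\R^{1+d}$ of the domains of $\psi^\pm$ are contractible. So
$\psi^\pm$ have lifts $\widetilde\psi^\pm$ that agree with $\widetilde\Theta$
near $t=0$ and $t=T$ respectively.

Let $\K$ be the closed $\delta'$-neighborhood of $\widetilde K$. For small
$\delta'$ it projects injectively to $\T^d$, and there are open convex sets with
\[
 \K\subset\Omega_2\Subset\Omega_1\Subset\Omega,\qquad \diam\Omega<T_1 .
\]
By Dini's theorem, $\dist(x,\R^d\setminus\K)$ converges uniformly to
$\dist(x,\R^d\setminus\widetilde K)$ as $\delta'\downarrow0$. The limit is at
most the value of $\varrho$ at the projection of $x$. Hence, for small $\delta'$,
the $\M$-components of $\widetilde\psi^+$ and of the time reversal of
$\widetilde\psi^-$ satisfy the hypothesis of Theorem~\ref{thm:approx}.

\medskip
\noindent\emph{Step 2: A trajectory in the universal cover.}
Fix $p\in\M$, and let $m,\delta$ be as in Lemma~\ref{lem:local}. Apply
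Theorem~\ref{thm:approx}, with $m+1$ in place of $m$, forward on $[0,T_1]$ and
backward on $[2T_1,T]$. The states at times $T_1$ and $2T_1$ are within $\delta$
of $(p,0)$. Join them on $[T_1,2T_1]\times\Omega_1$ by Lemma~\ref{lem:local}. On
both sides of each junction the pieces are wave maps with the same Cauchy data,
so they fit together smoothly.

For the $\R^{n_0}$-component, apply Lemma~\ref{lem:linear} on $[0,T]$, with $H=0$
and with the data of $\widetilde\Theta$ multiplied by $\varphi$. By finite speed
of propagation, the result agrees on $\Omega_2$ with the corresponding component
of $\widetilde\Theta$ for $t$ near $0$ and $T$.

We have obtained a smooth map
$\widetilde\phi:[0,T]\times\Omega_2\to\R^{n_0}\times\M$. It is a wave map on
$[0,T]\times\K$, and it equals $\widetilde\Theta$ for $t$ near $0$ and $T$.

\medskip
\noindent\emph{Step 3: Return to the torus.}
The set $\Omega_2$ is contractible and $\R^{n_0}\times\M$ is simply connected. So
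there is a smooth homotopy $\widetilde\Theta_s$, $0\le s\le1$, from
$\widetilde\Theta$ to $\widetilde\phi$ on $[0,T]\times\Omega_2$ that is
stationary for $t$ near $0$ and $T$. Take a smooth function $\varphi_1$ with
values in $[0,1]$, compactly supported in the interior of $\K$ and equal to $1$
near $\widetilde K$.

On the image of $\K$ in $\T^d$, define $\phi(t,x)$ to be the projection to $\N$
of $\widetilde\Theta_{\varphi_1(x)}(t,x)$. Elsewhere put $\phi=\Theta$. Then
$\phi$ is smooth, $\phi[0]=\mathbf a$ and $\phi[T]=\mathbf b$. The force
$f:=\W(\phi)$ is tangent to $\N$. It vanishes near $[0,T]\times K$ and for $t$
near $0$ and $T$. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A harmonic map is a static wave map, so it is forward and backward regular. This
proves (a).

For (b) we use the theorem of Sterbenz and Tataru \cite{ST}: if a smooth wave map
from a backward light cone in $\R^{1+2}$ to a compact manifold does not extend
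smoothly to the tip, then there is a non-constant harmonic map on $\R^2$ whose
energy is at most the limiting energy on the sections of the cone. This statement
is local, so it applies on $\T^2$. In our normalization, a non-constant harmonic
map from $\R^2$ to $\Sp^k$ has energy at least $8\pi$. Hence states of energy less
than $8\pi$ generate global smooth solutions, and they are forward and backward
regular. They are also null-homotopic. This is automatic for $k\ge3$, and for
$k=2$ it follows from $\int|\nabla a_0|^2\ge8\pi|\deg a_0|$.
Theorem~\ref{thm:main} now applies.
\end{proof}

\end{document}
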